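\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Afp}{\mathbb{A}_f^p}
\newcommand{\cA}{\mathcal{A}}
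\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fo}{\mathfrak{o}}

\title[Galois orbits of CM points modulo $p$]{Galois orbits of CM points modulo $p$ in arbitrary Newton strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\renewcommand{\contentsname}{Capitvla}
\renewcommand{\refname}{\textsc{Bibliographia}}
\renewcommand{\abstractname}{Epitome}

\begin{abstract}
We prove an Andr\'e--Oort theorem for the reductions, modulo a fixed prime, of Galois orbits of CM points in the Siegel modular variety. It is unconditional and applies to every Newton stratum. In particular, a curve that contains infinitely many reduced orbits of CM points which acquire no new endomorphisms is special. We deduce that the reduced orbits of Weyl CM points equidistribute in their central leaves.
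\end{abstract}

\maketitle
\tableofcontents

\section{\textsc{Introdvctio}}

Which subvarieties of the moduli space of abelian varieties contain many points with complex multiplication (CM)? In characteristic $0$, only the special ones do. This was shown by Andr\'e \cite{Andre98} for products of two elliptic curves and by Tsimerman \cite{Tsimerman} in general. Over an algebraic closure $\F$ of $\F_p$ every abelian variety has CM, so single points carry no information. Edixhoven and Richard \cite{ER} proposed to use instead the reduction of an entire Galois orbit of CM points. Under the generalised Riemann hypothesis (GRH), they proved that a plane curve containing infinitely many reduced orbits of pairs of CM $j$-invariants is a vertical line, a horizontal line, or a component of a modular curve.

In their setting only ordinary points matter, since there are finitely many supersingular $j$-invariants. For abelian varieties of higher dimension there are intermediate Newton strata, where neither canonical lifts nor Serre--Tate tori are available. What becomes of the theorem there, and can one do without GRH? These are the questions that we address.

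Fix a prime $p$, integers $g\geq 1$ and $n_0\geq 3$ with $p\nmid n_0$, and embeddings of $\Qbar$ into $\mathbb{C}$ and $\Qbar_p$. Let $\cA$ be the moduli scheme over $\Z_{(p)}$ of principally polarised abelian varieties of dimension $g$ with level $n_0$ structure. A CM point $x\in\cA(\Qbar)$ has an abelian variety $A_x$, a Mumford--Tate torus $T_x$, a reflex field $E_x$ of degree at most $2^g$, and a reduction $\bar x\in\cA(\F)$. We put
\[
O(x)=\Gal(\Qbar/E_x)\cdot x,\qquad P(x)=\{\bar y: y\in O(x)\},\qquad \mu_x(Z)=\frac{\#\{y\in O(x):\bar y\in Z\}}{\#O(x)},
\]
and call $P(x)$ the \emph{packet} of $x$. Write $\End^0=\End\otimes\Q$. We denote by $D(x)$ the absolute discriminant of the intersection of $\End(A_{\bar x})$ with the centre of $\End^0(A_x)$.

A packet lies in one \emph{central leaf} in the sense of Oort \cite{Oort}, that is, in a locus on which the polarised $p$-divisible group is geometrically constant. The special subvarieties must therefore include the leaves of Shimura subvarieties. Since these may have bad reduction, we define them through Hecke orbits. Let $y$ be a CM point. Call a connected semisimple $\Q$-subgroup $N$ of $\Sp(H_1(A_y,\Q))$ \emph{admissible} if $T_y$ normalises it and none of its $\Q$-simple factors is compact over $\R$. Such a group defines a Shimura subvariety through $y$. Let $\widetilde N$ be its simply connected cover. Moving the prime-to-$p$ Tate module of $A_y$ and its level structure by $\widetilde N(\Afp)$ gives the Hecke orbit $\cH(y,N)$ of $y$ in that subvariety. A subvariety of $\cA_\F$ is \emph{special} if it is an irreducible component of the Zariski closure of the reduction of some $\cH(y,N)$. For the relation between Hecke orbits and leaves at primes of good reduction, see \cite{DvH}.

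For a closed subset $Z\subseteq\cA_\F$, let $Z^{\mathrm{sp}}$ be the union of the special subvarieties of positive dimension contained in $Z$. Our main result is the following.

\begin{thm}\label{thm:main}
There exists $\delta=\delta(g,p,n_0)>0$ with the following property. For every closed $Z\subseteq\cA_\F$ and every $\varepsilon>0$ there is $c>0$ such that all CM points $x\in\cA(\Qbar)$ satisfy
\[
\mu_x(Z\setminus Z^{\mathrm{sp}})\leq c\,D(x)^{\varepsilon}\,\#P(x)^{-\delta}.
\]
\end{thm}

Call $x$ \emph{tight} if $\End^0(A_x)=\End^0(A_{\bar x})$. This holds whenever $\End^0(A_{\bar x})$ is commutative, whatever the Newton polygon, and also whenever $\bar x$ is ordinary. For tight points the factor $D(x)^\varepsilon$ can be dropped, and we obtain an unconditional counterpart for $\cA$ of the theorem of Edixhoven and Richard.

\begin{cor}\label{cor:tight}
For every closed $Z\subseteq\cA_\F$ there is $c>0$ such that $\mu_x(Z\setminus Z^{\mathrm{sp}})\leq c\,\#P(x)^{-\delta/2}$ for all tight CM points $x$. In particular, $Z\setminus Z^{\mathrm{sp}}$ contains only finitely many packets of tight CM points, and an irreducible closed curve that contains infinitely many of them is special.
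\end{cor}

Edixhoven and Richard need GRH to find small split primes. We work with the prime $p$ itself. After a $p$-power isogeny, a Frobenius element of the Galois group acts on $O(x)$ through a fixed Hecke correspondence. It therefore preserves heights, while modulo $p$ it raises coordinates to a power. This lets us lift a polynomial of very large degree to an expression of small height. We arrange that the expression is divisible by a high power of $p$ at the points reducing into $Z$, and the product formula forces it to vanish. Playing a Frobenius congruence against the product formula is an idea familiar from Dobrowolski \cite{Dobrowolski} and Amoroso and David \cite{AD}. The main difficulty outside the ordinary locus is that the lift of Frobenius can expand some directions $p$-adically. We handle this by solving for those directions backwards in time, as in the Lyapunov--Perron method of hyperbolic dynamics.

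For the most generic CM points we can identify the limit of the packets. Following \cite{CO}, call $x$ a \emph{Weyl CM point} if $K_x=\End^0(A_x)$ is a field of degree $2g$ whose normal closure has degree $2^gg!$. Let $K_x^+$ be its maximal real subfield.

\begin{thm}\label{thm:weyl}
Let $g\geq2$ and let $x_1,x_2,\ldots$ be Weyl CM points reducing into one non-supersingular central leaf $\cC$. Suppose that the discriminant of $K_{x_i}^+\cap\End(A_{\bar x_i})$ tends to infinity. Then $\mu_{x_i}(Z)\to0$ for every nowhere dense closed subset $Z\subseteq\cC$.
\end{thm}

The hypothesis says that no subsequence of packets stays on a fixed Hilbert modular subvariety. It holds, for instance, if the fields $K_{x_i}^+$ are pairwise non-isomorphic.

Our results have two limitations. Theorem \ref{thm:main} gives nothing for packets that are smaller than every power of $D(x)$, which can occur only for points that are not tight. Moreover, in dimension greater than one, we determine the closure of a family of packets only in the situation of Theorem \ref{thm:weyl}.

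Besides \cite{ER}, the closest earlier works are those of Herrero, Menares and Rivera-Letelier \cite{HMRL} and of Disegni \cite{Disegni} on the $p$-adic distribution of CM points on modular and Shimura curves. Moonen \cite{Moonen} used lifts of Frobenius to treat canonical lifts on subvarieties in characteristic $0$. Different analogues of the Andr\'e--Oort conjecture in characteristic $p$ have been proved by Jiang \cite{Jiang}, for special subvarieties of positive dimension in the ordinary locus of products of GSpin Shimura varieties, and by Campagna and Dill \cite{CD}, for plane curves that preserve endomorphism rings.

Section \ref{sec:prep} collects what we need about CM points and leaves. We construct the auxiliary polynomial in Section \ref{sec:aux}. Theorem \ref{thm:main} and Corollary \ref{cor:tight} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:weyl} in Section \ref{sec:weyl}.

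\section{\textsc{Praeparatio} -- CM points and central leaves}\label{sec:prep}

Put $d=g(g+1)/2$. Embed the minimal compactification of $\cA$ into $\PP^M_{\Z_{(p)}}$, with $M>d$, by modular forms $X_0,\ldots,X_M$ of one weight \cite[Chapter V]{FC}. The degree of a locally closed subset of $\PP^M$ is the sum of the degrees of the irreducible components of its closure. We use B\'ezout's inequality for this degree freely. Let $h(x)$ be the maximum of $1$ and the logarithmic Weil height of $x$. The letter $C$ denotes positive constants, varying from line to line, that depend only on $g,p,n_0$ and on choices made once and for all. The same goes for the constants implied by $\ll$ and $\asymp$.

We use the main theorem of complex multiplication in the following form. For $\tau\in\Gal(\Qbar/E_x)$, the map induced by $\tau$ from the adelic Tate module of $A_x$ to that of $A_{\tau x}$ is the composite of an element of $T_x(\mathbb{A}_f)$ with a quasi-isogeny. In particular,
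\begin{equation}\label{eq:cm}
\text{$\tau\colon T_pA_x\to T_pA_{\tau x}$ is induced by an isomorphism of $p$-divisible groups.}
\end{equation}
Here and below, homomorphisms of $p$-divisible groups in characteristic $0$ are taken over the integers of a sufficiently large finite extension of $W(\F)[1/p]$. Their polarisations are considered up to scalars. By the Shimura--Taniyama theory, the Frobenius endomorphism of $A_{\bar x}$ over a large finite field lifts to an element of $T_x(\Q)$. We call such lifts \emph{Frobenius elements} of $x$.

Let $D_0(x)$ be the absolute discriminant of the centre of $\End(A_x)$. Tsimerman \cite[\S\S3--5]{Tsimerman} deduced from the averaged Colmez formula \cite{AGHM,YZ} that there is $\eta>0$ such that
\begin{equation}\label{eq:tsim}
h(x)\ll_\varepsilon D_0(x)^\varepsilon\quad\text{for all }\varepsilon>0,\qquad \#O(x)\gg D_0(x)^\eta .
\end{equation}
He states the first bound for the Faltings height of a simple CM abelian variety with maximal endomorphism ring. The general case follows because $A_x$ has an isogeny of degree at most $D_0(x)^C$ to a product of such varieties, and because $h(x)$ is bounded linearly in terms of the Faltings height.

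A \emph{type} is the polarised $p$-divisible group $\cG$ of a CM point, provided that $\cG=\bigoplus_\lambda\cG_\lambda$ where $\cG_\lambda$ has isoclinic reduction of slope $\lambda$. This decomposition is unique, since reduction is injective on endomorphisms. A CM point \emph{has type $\cG$} if its polarised $p$-divisible group is isomorphic to $\cG$. The following lemma is a variant of the finiteness theorems of Kisin, Lam, Shankar and Srinivasan \cite{KLSS} and uses inertia in the same way.

\begin{lem}\label{lem:types}
There are a finite set of types, a finite set of central leaves and an integer $e_0$ with the following property. For every CM point $x$, the packet $P(x)$ lies in one of these leaves. Moreover, there are a CM point $x'$ of one of these types and a $p$-power quasi-isogeny $\alpha\colon A_{x'}\to A_x$ such that $p^{e_0}\bar\alpha^{\pm1}$ are isogenies. It respects the level structures and, up to a scalar, the polarisations.
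\end{lem}

\begin{proof}
The reductions of CM points lie in finitely many central leaves by \cite[Theorem 1.3]{KLSS}. A packet lies in a single leaf by \eqref{eq:cm}.

An open subgroup of inertia acts on $V_pA_x$ through the reflex norm of the Hodge cocharacter. This is a minuscule cocharacter of a maximal torus of $\GSp_{2g,\Q_p}$, and there are finitely many conjugacy classes of such pairs. So the polarised groups $A_x[p^\infty]$ fall into finitely many quasi-isogeny classes. Each class contains a type, because the parts of slopes $\lambda$ and $1-\lambda$ are in duality and we can choose a self-dual lattice adapted to them.

Fix a type $\cG$ with reduction $\X$, and a local field over which $\cG$ and its CM are defined. Let $J$ be the reductive $\Q_p$-group of self-quasi-isogenies of the polarised group $\X$. The inertia group acts on $T_p\cG$ through the CM algebra, by automorphisms of $\cG$. Choose a finite tuple $u$ of these automorphisms that generates the same $\Q_p$-algebra as all of them, and view it in $J(\Q_p)$.

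A quasi-isogeny $\alpha\colon\cG\to A_x[p^\infty]$ of polarised groups defines a Dieudonn\'e lattice $\mathsf M$ in the isocrystal of $\X$. Conjugating a finite subgroup of $\cG$ by inertia does not change its reduction, so $u$ stabilises $\mathsf M$. By \cite[Theorem 1.4]{RZ}, the Dieudonn\'e lattices that are self-dual up to a scalar are bounded modulo $J(\Q_p)$. Thus $\mathsf M=j\mathsf M'$ with $j\in J(\Q_p)$ and $\mathsf M'$ in a fixed bounded set, and $j^{-1}uj$ is bounded. The entries of $u$ commute and are semisimple, so the conjugacy class of $u$ is closed. Hence $j=zj'$, where $z\in J(\Q_p)$ centralises $u$ and $j'$ lies in a fixed compact set.

The Hodge filtration of $\cG$ is a sum of joint eigenspaces of $u$, because Hodge--Tate weights are determined by inertia. So $z$ preserves it, and $z$ lifts to a self-quasi-isogeny of $\cG$ by Grothendieck--Messing theory. Replace $\alpha$ by $\alpha z$ and define $x'$ by the lattice $\alpha(T_p\cG)$.
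\end{proof}

By \eqref{eq:cm}, the conclusion of the lemma persists for $\tau x$, $\tau x'$ and $\tau\alpha$ whenever $\tau\in\Gal(\Qbar/E_x)$. Let $\cC'$ and $\cC$ be the leaves of $\bar x'$ and $\bar x$. Let
\[
\cR\subseteq\cC'\times\cC
\]
be the closed set of pairs related by a quasi-isogeny with the properties of $\bar\alpha$. Both projections of $\cR$ have finite fibres, because the bounded quasi-isogenies between two fixed $p$-divisible groups form finitely many orbits under the automorphisms of either. Also, $\End(\cG)$ has finite index in $\End^0(\cG)\cap\End(\X)$. Consequently
\begin{equation}\label{eq:compare}
\#P(x)\asymp\#P(x'),\qquad D(x)\asymp D(x')\asymp D_0(x').
\end{equation}

\begin{lem}\label{lem:tight}
If $x$ is tight, then $\#P(x)\gg D(x)^\eta$.
\end{lem}

\begin{proof}
By \eqref{eq:tsim} and \eqref{eq:compare}, it suffices to bound the fibres of $O(x')\to P(x')$. Suppose that $y_1,y_2\in O(x')$ have the same reduction. They are isogenous and tight, so the identity of their reduction lifts to a quasi-isogeny $A_{y_1}\to A_{y_2}$. It respects polarisations and level structures and is an isomorphism away from $p$. At $p$ it defines an element of $\End^0(\cG)^\times\cap\Aut(\X)$. Given $y_1$, the coset of this element modulo $\Aut(\cG)$ determines $y_2$, and there are finitely many cosets.
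\end{proof}

\begin{lem}\label{lem:constant}
Let $S$ be a smooth irreducible variety over $\F$ with a morphism to a central leaf. If the geometric $\ell$-adic monodromy of the induced abelian scheme is finite for some $\ell\neq p$, then the morphism is constant.
\end{lem}

\begin{proof}
Let $A_0$ be a closed fibre and $A$ the generic fibre over an algebraic closure $\Omega$ of $\F(S)$. Over a suitable finitely generated field, $A$ and $A_0$ have isomorphic $\ell$-adic Galois representations. By the theorem of Zarhin and Mori \cite[XII, Th\'eor\`eme 2.5]{MB}, there is an isogeny $A_{0,\Omega}\to A$. We have $A[p^\infty]\simeq A_0[p^\infty]_\Omega$, and every endomorphism of the latter is defined over $\F$. So the kernel of the isogeny is defined over $\F$. Hence $A$ descends to $\F$, together with its polarisation and level structure.
\end{proof}

Let now $N$ be admissible for a CM point $y$. The connected Shimura variety of $\widetilde N$ through $y$, at the level induced by $\cA$, is finite over its image in $\cA$. Let $\cS$ be the normalisation of $\cA$ in it, over the integers of a large finite extension of $W(\F)[1/p]$. Its prime-to-$p$ level covers are components of pull-backs of those of $\cA$. Hence $\widetilde N(\Afp)$ acts on $\cS$ by finite \'etale correspondences. They preserve the closure in $\cS_\F$ of the reduced Hecke orbit of $y$, and they act transitively on that orbit. So the closure is equidimensional and is smooth at every point of the orbit. We denote by $W(y,N)$ its component through the reduction of $y$. The image of $W(y,N)$ in $\cA_\F$ is special.

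\begin{lem}\label{lem:positive}
If no Frobenius element of $y$ centralises $N$, then $\dim W(y,N)>0$.
\end{lem}

\begin{proof}
Let $\gamma$ be a Frobenius element that is central in $\End^0(A_{\bar y})$, and let $\ell\neq p$ be a prime at which $N$ splits. If the reduced orbit is finite, then the image of $\widetilde N(\Q_\ell)$ lies in the product of $\End^0(A_{\bar y})^\times$ with a compact set. So $a^{-1}\gamma a$ is bounded for $a\in\widetilde N(\Q_\ell)$. Along a unipotent one-parameter subgroup this expression is polynomial, hence constant. These subgroups generate $\widetilde N$, so $\gamma$ centralises $N$.
\end{proof}

\section{\textsc{Constrvctio} -- the auxiliary polynomial}\label{sec:aux}

Fix one of the types $\cG$ of Lemma \ref{lem:types}. It is defined, together with its CM, over the ring of integers $\fo$ of a finite extension $L/\Q_p$ with residue field $\F_q$. We assume that $L$ contains all extensions of $\Q_p$ of degree at most $2^g$, and that the leaves of Lemma \ref{lem:types} are defined over $\F_q$. Let $\X=\cG_{\F_q}$, and let $\cC'$ be its central leaf.

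The $q$-Frobenius of $\X$ commutes with the CM algebra, so it is an element $\pi$ of that algebra. After an unramified extension of $L$, all $q^\lambda$ are integers and $\pi$ acts on $\cG_\lambda$ as $q^\lambda$ times an automorphism. Then $\pi$ is an endomorphism of $\cG$ that multiplies the polarisation by $q$. Its kernel is
\[
\Gamma=\textstyle\bigoplus_\lambda\cG_\lambda[q^\lambda].
\]
A CM point $y$ of type $\cG$ thus has a canonical subgroup $\Gamma_y\subseteq A_y$. Let $\varphi(y)$ be the point given by $A_y/\Gamma_y$, with the induced principal polarisation and level structure. It has type $\cG$ and reduces to the image of $\bar y$ under the $q$-Frobenius. By \eqref{eq:cm}, we have $\tau\Gamma_y=\Gamma_{\tau y}$ for all $\tau\in\Gal(\Qbar/E_y)$.

We now interpolate these points. Let $\cI$ be the moduli scheme of isogenies between points of $\cA$ that multiply the polarisation by $q$ and respect the level structure. Its projections $\pr_1,\pr_2\colon\cI\to\cA$ are finite \'etale over $\Q$. The Frobenius isogeny defines a morphism $\cC'\to\cI$. Cover $\cC'$ by finitely many affine open sets $U$ over $\F_q$, each of which maps into an affine open set $\cI^0\subseteq\cI_\fo$ on which both pull-backs of some $X_j$ are invertible. Fix $U$, say with $j=0$, and put $t=(X_1/X_0,\ldots,X_M/X_0)$. Choose affine coordinates $u=(t\circ\pr_1,t\circ\pr_2,\ldots)$ on $\cI^0$, and let $\Phi(u)=0$ be a system of equations for $\cI^0$.

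The Igusa variety, which parametrises the isomorphisms of $\X$ with the polarised $p$-divisible group over $\cC'$, is a perfect scheme and is integral over $\cC'$ \cite[Proposition 4.3.3, Corollary 4.3.5, Proposition 4.3.8]{CS}. Let $\Spec R$ be its part over $U$. Put $\cW=W(R)\otimes_{W(\F_q)}\fo$, and let $F$ be the $\fo$-linear lift of the $q$-Frobenius to $\cW$. By the Serre--Tate theorem, the universal abelian scheme over $R$ has a unique lift $\mathbf A$ to $\cW$ with $p$-divisible group $\cG_\cW$. Identify the $p$-divisible group of $\mathbf A/\Gamma$ with $\cG_\cW$ by means of $\pi$. Uniqueness then gives $\mathbf A/\Gamma=F^*\mathbf A$. We obtain a $\cW$-point of $\cI^0$, whose coordinates we write as
\[
u=(t,Ft,\ldots).
\]

Let $y$ have type $\cG$ and reduce into $U$. An isomorphism $\cG\simeq A_y[p^\infty]$ gives an $\F$-point of $\Spec R$, and thus an evaluation map $\cW\to W(\F)\otimes_{W(\F_q)}\fo$. This map sends $F^it$ to $t(\varphi^iy)$ and commutes with Frobenius. Therefore $\varphi(y)$ is the conjugate of $y$ by a Frobenius automorphism over $L$. Since $E_y\subseteq L$, we conclude that \emph{$\varphi$ permutes $O(y)$ and commutes there with the Galois action}.

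Let $\cB$ be the ring of those elements of $\cW$ that are polynomials over $L$ in Teichm\"uller elements. It is dense in $\cW$ and stable under $F$, and $\cB\cap p\cW=p\cB$. The next lemma describes $t$ by a difference equation whose linear part is constant.

\begin{lem}\label{lem:system}
There are vectors $v$ and $w$ over $\cW$, an invertible diagonal matrix $\Lambda$ over $L$, a matrix $\beta$ over $\cB$, and vectors $Q_0,Q_1,Q_2$ of polynomials over $\cB$, such that
\[
t=Q_0(v),\qquad v=\beta w+pQ_1(v),\qquad Fw=\Lambda w+pQ_2(v).
\]
\end{lem}

\begin{proof}
The module $u^*\Omega^1_{\cI^0/\fo}[1/p]$ is generated by $du$, with relations $\Phi'(u)\,du=0$, where $\Phi'$ is the Jacobian matrix. Through $\pr_1$ and the Kodaira--Spencer isomorphism, it is also equal to $\Sym^2\omega_\cG\otimes_\fo\cW[1/p]$. Let $\theta$ be a basis of $\Sym^2\omega_\cG[1/p]$ in which $q^{-1}\Sym^2\pi^*$ is a diagonal matrix $\Lambda$. After scaling, $\theta=a\,d(t\circ\pr_1)$ for a matrix $a$ over $\cW$. The same construction for $F^*\mathbf A$ gives the forms $F(a)\,d(t\circ\pr_2)$. These are equal to $\Lambda\theta$, by functoriality of the Kodaira--Spencer map for the isogeny $\mathbf A\to F^*\mathbf A$. Put $a_1=(a,0,0)$ and $a_2=(0,Fa,0)$. It follows that there are matrices $b,c_1,c_2$ over $\cW[1/p]$ with
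\begin{equation}\label{eq:linear}
1-ba_1=c_1\Phi'(u),\qquad a_2-\Lambda a_1=c_2\Phi'(u).
\end{equation}

Let $p^e$ clear the denominators of $\Lambda,b,c_1,c_2$, and put $m=2e+1$. Approximate $u,a,b,c_1,c_2$ modulo $p^{2m}\cW$ by $\hat u,\hat a,\hat b,\hat c_1,\hat c_2$ with entries in $\cB[1/p]$. We do this in such a way that $\hat u=(\hat t,F\hat t,\ldots)$, and we put $\hat a_1=(\hat a,0,0)$ and $\hat a_2=(0,F\hat a,0)$. Define
\[
v=p^{-m}(u-\hat u),\qquad w=p^{-e}\hat a_1v.
\]
Both have entries in $\cW$, and $Fw=p^{-e}\hat a_2v$. The first equation of the lemma is clear.

The entries of $\Phi(\hat u)$ lie in $p^{2m}\cB$. So Taylor expansion of $\Phi(\hat u+p^mv)=0$ gives $\Phi'(\hat u)v=p^mQ(v)$ for some $Q$ over $\cB$. The identities \eqref{eq:linear} hold for the approximations modulo $p^{m-e}\cB$. Applying them to $v$, we see that $v-p^e\hat bw$ and $p^e(Fw-\Lambda w)$ are $p^{m-e}$ times polynomials in $v$ over $\cB$. This gives the other two equations, with $\beta=p^e\hat b$.
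\end{proof}

Let $\zeta=(\zeta_1,\ldots,\zeta_l)$ be Teichm\"uller elements in which all the coefficients in Lemma \ref{lem:system} are polynomials. Note that $F\zeta_i=\zeta_i^q$. The point of the following lemma is that the number of variables does not grow with $k$.

\begin{lem}\label{lem:expand}
Let $n\geq k\geq1$. Every monomial of degree at most $Mqk$ in the entries of $t,Ft,\ldots,F^{k-1}t$ is congruent modulo $p^n\cW$ to
\[
p^{-Cn}\,\Psi(\zeta,w,F^kw),
\]
where $\Psi$ is a polynomial over $\fo$ of degree at most $Cnq^k$ in $\zeta$ and at most $Cn$ in the other variables.
\end{lem}

\begin{proof}
Let $0\leq i<k$. According as $|\Lambda_j|\leq1$ or $|\Lambda_j|>1$, we write
\begin{align*}
F^iw_j&=\Lambda_j^iw_j+p\sum_{0\leq r<i}\Lambda_j^{i-1-r}F^r(Q_{2,j}(v)),\quad\text{or}\\
F^iw_j&=\Lambda_j^{i-k}F^kw_j-p\sum_{i\leq r<k}\Lambda_j^{i-1-r}F^r(Q_{2,j}(v)).
\end{align*}
All powers of $\Lambda_j$ that occur lie in $\fo$. Insert these expressions into $F^iv=F^i\beta\cdot F^iw+pF^i(Q_1(v))$. Then each entry of $F^iv$ becomes a linear form in $w,F^kw$ plus $p$ times a polynomial of degree at most $C$ in $v,\ldots,F^{k-1}v$. Every coefficient lies in $\cW$ and is $p^{-C}$ times a polynomial over $\fo$ in $\zeta$ of degree at most $Cq^k$.

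The given monomial is a polynomial of degree at most $Ck$ in $v,\ldots,F^{k-1}v$. Substitute the expressions just found repeatedly, one factor at a time. Discard a term as soon as it has acquired $n$ of the explicit factors $p$, since it then lies in $p^n\cW$. A surviving term results from at most $C(k+n)$ substitutions. So the process ends, and the stated bounds on the degrees and denominators follow.
\end{proof}

Let $0\leq s\leq d$ and let $I\subseteq\{0,\ldots,M\}$ have $s+2$ elements. Consider the $q^{s+1}$ monomials of degree $(s+1)(q-1)$ in the $X_j$, $j\in I$, that have degree less than $q$ in each $X_j$ with $j\neq\min I$. Taking one of them on each factor of $(\PP^M)^k$ gives $q^{k(s+1)}$ multihomogeneous monomials. An \emph{$(I,k)$-form} $G$ is a non-zero linear combination of these with coefficients in $\{0,\pm1\}$. By uniqueness of expansions in base $q$, the form
\[
\overline G(X)=G(X,X^q,\ldots,X^{q^{k-1}})\in\F_p[X_j:j\in I]
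\]
is non-zero. Its degree is at most $Mq^k$.

\begin{prop}\label{prop:aux}
Let $x$ be a CM point of type $\cG$. Let $Y\subseteq\cC'$ be closed, defined over $\F_q$, of dimension at most $s$ and of degree at most $\Delta$. Suppose that $\mu_x(Y)\geq\mu>0$, and put $B=2\Delta h(x)/\mu$. Then there are $k\geq1$ with $q^k\leq B^C$ and, for each $I$ with $s+2$ elements, an $(I,k)$-form $G_I$ such that
\[
G_I(y,\varphi y,\ldots,\varphi^{k-1}y)=0\qquad\text{for all }y\in O(x).
\]
\end{prop}

\begin{proof}
Choose $U$ in our cover with $\mu_x(Y\cap U)\geq\mu/C$. Let $O'$ be the set of $y\in O(x)$ reducing into $Y\cap U$, and fix an evaluation map for each of them. Let $n\geq k$ be integers to be chosen.

The residues of the $\zeta_i$ generate a finite algebra over the coordinate ring of $U$. Hence the residues of the values of $\zeta$ on $O'$ lie on a subvariety of $\mathbb A^l_{\F_q}$ of dimension at most $s$ and degree at most $C\Delta$. For each set of $s+1$ among the $l$ variables, there is therefore a non-zero polynomial over $\F_q$ in these variables, of degree at most $C\Delta$, that vanishes at these residues. Lift it to a polynomial $f$ over $\fo$ of the same degree, monic for a fixed graded monomial order. The values of $f(\zeta)$ on $O'$ are divisible by a uniformiser of $\fo$.

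We may thus replace each $\Psi$ in Lemma \ref{lem:expand} by its remainder modulo suitable powers $f^{Cn}$, without changing the congruence on $O'$. A monomial in $\zeta$ that occurs in a remainder has degree at most $Cnq^k$, and at most $s$ of its exponents exceed $Cn\Delta$. So the remainders involve at most $(2n\Delta)^Cq^{ks}$ monomials in total, and their coefficients matter only modulo $p^{Cn}$.

Dehomogenise the $q^{k(s+1)}$ monomials attached to $I$ by $X_0$ on each factor, and evaluate them at $(y,\ldots,\varphi^{k-1}y)$. We have shown that, as functions on $O'$ modulo $p^n$, they generate a group of order at most $2^{(2n\Delta)^{C_0}q^{ks}}$ for a constant $C_0$. Let $k$ be minimal with $q^k>(2n\Delta)^{C_0}$. Then two different subsets of the monomials have the same sum in this group. Their difference is an $(I,k)$-form $G_I$ whose dehomogenised value $\xi(y)$ is divisible by $p^n$ for all $y\in O'$.

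We have $\xi(\tau y)=\tau\xi(y)$ for $\tau\in\Gal(\Qbar/E_x)$. The points $\varphi^ix$ are conjugates of $x$, so the height of $\xi(x)$ is at most $Ckh(x)$. A proportion at least $2^{-g}\mu/C$ of the conjugates of $\xi(x)$ over $\Q$ is divisible by $p^n$. If $\xi(x)\neq0$, the product formula therefore gives $\mu n\leq Ckh(x)$, and so
\[
n\leq CB\log(2n\Delta).
\]
Take $n=\lceil C_1B^2\rceil$ for a large constant $C_1$. Then this inequality fails, while $n\geq k$ and $q^k\leq B^C$. Hence $\xi$ vanishes on $O(x)$.
\end{proof}

\section{\textsc{Probatio} -- proof of Theorem \ref{thm:main}}\label{sec:proof}

We keep the notation of Proposition \ref{prop:aux}. Let $Y^+\subseteq\PP^M_{\F_p}$ be the common zero set of the forms $\overline{G}_I$. Its degree is at most $B^C$. Its dimension is at most $s$, because an irreducible projective variety of larger dimension has $s+2$ algebraically independent homogeneous coordinates.

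\begin{prop}\label{prop:dichotomy}
Either $\#P(x)\leq B^C$, or for every $y\in O(x)$ there is an admissible group $N$, centralised by no Frobenius element of $y$, such that $\cH(y,N)$ reduces into $Y^+$.
\end{prop}

\begin{proof}
\emph{Step 1: an invariant subvariety of small degree.} We intersect with Hecke translates, as in \cite{Edixhoven}. For $y\in O(x)$, the branch of $\cI$ through $A_y\to A_y/\Gamma_y$ defines an isomorphism from the germ of $\cA(\mathbb C)$ at $y$ to its germ at $\varphi y$. We denote it by $\varphi$ as well. We claim that there is a closed subvariety $V\subseteq\cA_{E_x}$, irreducible over $E_x$, of degree at most $B^C$ and containing $O(x)$, such that for all $y\in O(x)$:
\begin{enumerate}
\item[(a)] $V$ is smooth at $y$;
\item[(b)] $\varphi$ maps the germ of $V$ at $y$ onto the germ of $V$ at $\varphi y$;
\item[(c)] each $G_I(z,\varphi z,\ldots,\varphi^{k-1}z)$ vanishes on the germ of $V$ at $y$.
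\end{enumerate}
These conditions can be read on formal germs, and all the data are Galois equivariant. So each of them holds either at all points of $O(x)$ or at none.

Start with the component $V$ of $\cA_{E_x}$ that contains $x$. If (a) fails, then $O(x)$ lies in the singular locus of $V$. If (a) holds and (b) fails, then $O(x)$ lies on the components of $\pr_2(\pr_1^{-1}V)$ that are not contained in $V$, and we intersect these with $V$. If (a) holds and (c) fails, pull $V$ back to the space of chains of $k-1$ isogenies from $\cI$. Take the zero set of $G_I$ on those components on which it is not identically zero, and project it to $V$. The space of chains is finite \'etale of degree at most $C^k$ over $\cA_\Q$. On its minimal compactification, the $k$ pull-backs of $\mathcal O(1)$ are isomorphic. Hence in all three cases $O(x)$ lies in a proper closed subset of $V$, defined over $E_x$, of degree at most $(q^k\deg V)^C$. Replace $V$ by a component of this subset that contains $x$. After at most $d$ steps the claim is proved.

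\emph{Step 2: the group $N$.} Choose $i\geq1$ such that $\varphi^i$ is the identity on $O(x)$. The composite isogeny $A_y\to A_{\varphi^iy}=A_y$ lifts the Frobenius endomorphism over $\F_{q^i}$. After replacing $i$ by a multiple, it is a Frobenius element $\gamma_y\in T_y(\Q)$, and $\gamma_{\tau y}=\tau\gamma_y$.

Fix $y$. Let $V_y$ be the complex component of $V$ through $y$, and let $H\supseteq T_y$ be its generic Mumford--Tate group. Let $z_0$ be a point of the Siegel space above $y$, and let $\widetilde V\subseteq H(\R)^+z_0$ be the irreducible analytic component through $z_0$ of the preimage of $V_y$. By (b), the element $\gamma_y$ preserves the germ of $\widetilde V$ at $z_0$. Hence it preserves $\widetilde V$.

Let $\Theta$ be the stabiliser of $\widetilde V$ in $H^{\mathrm{ad}}(\R)^+$, a closed subgroup. The monodromy group of the smooth locus of $V_y$ preserves $\widetilde V$. That locus contains a CM point, so a subgroup of finite index of the monodromy group is Zariski dense in $H^{\mathrm{der}}$ \cite[Proposition 2]{Andre92}. Therefore the Lie algebra of $\Theta$ is an ideal. The image of $\gamma_y$ in $H^{\mathrm{ad}}(\R)$ lies in a compact torus. So the closure of the group that it generates has the same Lie algebra as its Zariski closure, and this Lie algebra is defined over $\Q$. Let $N$ be the product of those $\Q$-simple factors of $H^{\mathrm{der}}$ on which $\gamma_y$ acts with infinite order. We conclude that
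\[
N(\R)^+z_0\subseteq\widetilde V .
\]
The group $N$ is admissible, since a compact $\Q$-simple factor would be centralised by $T_y$.

\emph{Step 3: the case where $N\neq1$ for all $y$.} By construction, no Frobenius element of $y$ centralises $N$. The germs $\varphi^j$ at $y$ are induced by elements of $\GSp_{2g}(\Q)$. So the identities (c) continue analytically to all of $\widetilde V$.

Let $y_1\in\cH(y,N)$. It is a CM point of type $\cG$. By strong approximation, $y_1$ is the image of $az_0$ for some $a\in\widetilde N(\Q)$ that is congruent to $1$ modulo $q^k$ on $T_pA_y$. The prime-to-$p$ quasi-isogeny $a\colon A_y\to A_{y_1}$ matches the kernels of the isogenies $A_y\to A_{\varphi^jy}$ and $A_{y_1}\to A_{\varphi^jy_1}$. For $j<k$, the congruence on $a$ shows that these kernels also correspond under parallel transport from $z_0$ to $az_0$. Since $az_0\in\widetilde V$, we get
\[
G_I(y_1,\varphi y_1,\ldots,\varphi^{k-1}y_1)=0 .
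\]
Reduction modulo $p$ gives $\overline G_I(\bar y_1)=0$. This is the second alternative.

\emph{Step 4: the case where $N=1$ for some $y$.} A power $\alpha$ of $\gamma_y$ is then central in $H$. So it comes from an endomorphism of the geometric generic fibre over $V_y$. Because of the level structure, this endomorphism is defined over the function field \cite[Theorem 2.4]{Silverberg}. By Galois conjugation the same holds at every $y\in O(x)$.

Let $\cV$ be the normalisation of the closure of $V$ in $\PP^M$ over the integers of a large $p$-adic field. Each $y\in O(x)$ reduces to a point $b_0\in\cV(\F)$ above $\bar y$. By normality, $\alpha$ extends to the abelian scheme over a neighbourhood of $b_0$ \cite[Proposition I.2.7]{FC}. We claim that $b_0$ is an isolated point of the preimage of $\cC'$ in $\cV_\F$. This preimage has at most $C\deg V$ irreducible components, because $\cV_\F$ is finite over $\PP^M$ of degree at most $\deg V$. So the claim gives $\#P(x)\leq B^C$.

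Suppose that the claim fails. Then there is a smooth geometrically irreducible curve $S$ over a finite field $\F_{q'}$, with a non-constant map to $\cC'$, whose abelian scheme has an endomorphism $\alpha$. After replacing $\alpha$ by a power and enlarging $q'$, we may assume that $\alpha$ is the $q'$-Frobenius on one fibre. Up to isogeny, the $p$-divisible group over $S$ is a direct sum of parts indexed by the $p$-adic places $\nu$ of $\Q[\alpha]$. On the distinguished fibre, the part indexed by $\nu$ is isoclinic of slope $\nu(\alpha)/\nu(q')$. Newton polygons go up under specialisation and the polygon of the sum is constant, so the polygon of each part is constant.

Let $b$ be a closed point of $S$ of degree $m$, with Frobenius endomorphism $\pi_b$. It commutes with $\alpha$. The eigenvalues of $\pi_b\alpha^{-m}$ are units at the places above $p$ by what we have just seen. They are also units at the other finite places and have complex absolute value $1$. So the semisimple element $\pi_b\alpha^{-m}$ has finite order, bounded in terms of $g$. We now pass from the closed fibres to the generic one, much as in \cite[Proposition 4.1]{CD}. By Chebotarev's theorem, the geometric $\ell$-adic monodromy group has finite exponent and is therefore finite. This contradicts Lemma \ref{lem:constant}.
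\end{proof}

Say that a closed set $Z\subseteq\cA_\F$ \emph{absorbs} a CM point $y$ if it contains the image of some $W(y,N)$ of positive dimension. In that case $\bar y\in Z^{\mathrm{sp}}$. So Theorem \ref{thm:main} follows from the next statement.

\begin{thm}\label{thm:precise}
There is $\delta=\delta(g,p,n_0)>0$ such that the following holds for every closed $Z\subseteq\cA_\F$, every $\varepsilon>0$ and every CM point $x$. The proportion $\mu$ of the points of $O(x)$ that reduce into $Z$ but are not absorbed by $Z$ is at most $c(Z,\varepsilon)D(x)^\varepsilon\#P(x)^{-\delta}$.
\end{thm}

\begin{proof}
Assume that $\mu>0$, and let $\Sigma$ be the set of reductions of the points in question. Take $x'$ and $\cR\subseteq\cC'\times\cC$ as in Section \ref{sec:prep}, and put $h=h(x')$. Let $\F_{q_1}\supseteq\F_q$ be a field of definition of $Z$. Constants $c$ may depend on $Z$.

Let $Y\subseteq\cC$ be closed, defined over $\F_{q_1}$, of dimension $s$ and degree $\Delta$, with $\Sigma\subseteq Y$. We claim that either $\#P(x)\leq c(\Delta h/\mu)^C$, or there is another such set of smaller dimension and of degree at most $c(\Delta h/\mu)^C$.

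Transport $Y$ to $\cC'$ by $\cR$, take the closure, and take the union of its conjugates over $\F_q$. The resulting set $Y'$ has dimension at most $s$ and degree at most $c\Delta$, and $\mu_{x'}(Y')\geq\mu$. Apply Propositions \ref{prop:aux} and \ref{prop:dichotomy} to $x'$ and $Y'$. In the first alternative, \eqref{eq:compare} gives the bound on $\#P(x)$.

In the second alternative, transport $(Y')^+\cap\cC'$ back by $\cR$, and let $Y^*$ be the closure of the result in $\cA_\F$. It is defined over $\F_q$, has dimension at most $s$, and has degree at most $c(\Delta h/\mu)^C$. Let $y=\tau x\in O(x)$, and let $N$ be the group found for $\tau x'$. Through the quasi-isogeny $\tau\alpha$, the group $N$ is admissible for $y$ and no Frobenius element of $y$ centralises it. Each point of the reduction of $\cH(y,N)$ is related by $\cR$ to a point of the reduction of $\cH(\tau x',N)$. So $Y^*$ contains the image of $W(y,N)$, which has positive dimension by Lemma \ref{lem:positive}. If $Z$ does not absorb $y$, it follows that $\bar y$ lies on an irreducible component of $Y^*$ that is not contained in $Z$. Intersecting the union of all such components with $Z\cap\cC$ proves the claim.

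Start with $Y=Z\cap\cC$ and apply the claim repeatedly. Since $\Sigma$ is not empty, after at most $d+1$ steps we obtain $\#P(x)\leq c(h/\mu)^C$. Thus $\mu\leq c\,h\,\#P(x)^{-1/C}$. Finally, $h\ll_\varepsilon D(x)^\varepsilon$ by \eqref{eq:tsim} and \eqref{eq:compare}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tight}]
The bound follows from Theorem \ref{thm:main} with $\varepsilon=\eta\delta/2$ and from Lemma \ref{lem:tight}. It shows that the packets of tight points contained in $Z\setminus Z^{\mathrm{sp}}$ have bounded size. There are only finitely many packets of bounded size. Indeed, $P(x')$ is then of bounded size and stable under the $q$-Frobenius, so its points are rational over a fixed finite field, and $\cR$ has finite fibres. If $Z$ is an irreducible curve that is not special, then $Z^{\mathrm{sp}}$ is empty. This gives the last assertion.
\end{proof}

\section{\textsc{Peroratio} -- Weyl CM points}\label{sec:weyl}

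Let $g\geq2$, and let $y$ be a Weyl CM point with non-supersingular reduction. The only subfields of $K=K_y$ are $\Q$, $K^+$ and $K$. A Frobenius element $\gamma$ of $y$ is not totally real, so it generates $K$. By Tate's theorem, $\End^0(A_{\bar y})=K$ and $y$ is tight. The torus of elements of norm $1$ from $K$ to $K^+$ is $\Q$-simple, and neither $\gamma\bar\gamma$ nor $\gamma/\bar\gamma$ has finite order. So $\gamma$ generates a Zariski dense subgroup of a maximal torus of $\GSp_{2g}$, and this torus is $T_y$.

\begin{lem}\label{lem:monodromy}
Let $S$ be a smooth irreducible variety over $\F$ with a non-constant morphism to a central leaf, whose image contains $\bar y$. Then the endomorphism algebra of the geometric generic fibre is $\Q$ or $K^+$. For every $\ell\neq p$, the geometric $\ell$-adic monodromy group is accordingly open in $\Sp_{2g}(\Q_\ell)$ or in $\SL_2(K^+\otimes\Q_\ell)$.
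\end{lem}

\begin{proof}
The endomorphism algebra embeds into $K$ by specialisation. Let $G_\ell$ be the connected algebraic monodromy group of a model over a finite field. By the theorem of Zarhin and Mori it is reductive, and its commutant is the endomorphism algebra tensored with $\Q_\ell$. The connected geometric monodromy group is semisimple, so it is $G_\ell^{\mathrm{der}}$. It is non-trivial by Lemma \ref{lem:constant}, which excludes the algebra $K$.

The group $G_\ell$ contains the maximal torus $T_{y,\Q_\ell}$. Over $\Qbar_\ell$, a connected reductive subgroup of maximal rank in $\Sp_{2g}$ is a product of symplectic and general linear groups attached to an orthogonal decomposition. The commutant therefore forces $G_\ell^{\mathrm{der}}$ to be the group in the statement. The Lie algebra of the geometric monodromy group is an ideal that projects non-trivially to every simple factor. Hence that group is open.
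\end{proof}

We shall use the Hecke orbit theorem of Chai and Oort and of D'Addezio and van Hoften: a non-empty closed subset of $\cC$ that is stable under the Hecke correspondences of $\GSp_{2g}(\Afp)$ is equal to $\cC$. See \cite[Theorem I]{DvH}, and the remarks following it for $p=2$. It implies that
\begin{equation}\label{eq:hecke}
\text{no non-empty nowhere dense closed subset of $\cC$ is stable under $\Sp_{2g}(\Afp)$.}
\end{equation}
Indeed, the translates of such a subset under $\GSp_{2g}(\Afp)$ have the same degree and the same finite field of definition. So they are finite in number, and their union would contradict the theorem.

The proof below combines a monodromy argument in the manner of Chai \cite{Chai} with a limit of unipotent subgroups, an $\ell$-adic version of the mechanism behind \cite{CU}.

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
Suppose that the theorem fails. Choose a minimal nowhere dense closed $Z_0\subseteq\cC$ with $\limsup\mu_{x_i}(Z_0)>0$. It is irreducible, and the measure of each of its proper closed subsets tends to $0$. Pass to a subsequence along which $\mu_{x_i}(Z_0)$ is bounded away from $0$, and let $Z$ be the closure of $Z_0$ in $\cA_\F$.

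The hypothesis implies that $D(x_i)\to\infty$. By Theorem \ref{thm:precise} and Lemma \ref{lem:tight}, the proportion of $O(x_i)$ absorbed by $Z$ is bounded away from $0$ for large $i$. There are only countably many closed subsets of $Z$. We can therefore choose absorbed points $y_i\in O(x_i)$ that reduce into the smooth locus of $Z_0$, in such a way that every proper closed subset of $Z$ contains only finitely many terms of the sequence $(\bar y_i)$. Let $W(y_i,N_i)$ be the corresponding varieties. In particular, $\dim Z>0$.

Apply Lemma \ref{lem:monodromy} to the smooth locus of $Z_0$. If the generic endomorphism algebra were not $\Q$, a fixed order of rank $g$ would embed into all the rings $K_{y_i}^+\cap\End(A_{\bar y_i})$. By \eqref{eq:cm}, these have the same discriminants as the rings in the hypothesis, so this is impossible. Thus the monodromy of $Z_0$ is open in $\Sp_{2g}(\Q_\ell)$ for every $\ell\neq p$.

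The roots of $N_i$ with respect to $T_{y_i}$ form a non-empty closed subsystem that is stable under the Weyl group. So $N_i$ is $\Sp_{2g}$ or the restriction of scalars of $\SL_2$ from $K_{y_i}^+$. The first case is excluded by \eqref{eq:hecke}, because the closure of the reduced orbit is equidimensional of dimension at most $\dim Z$.

Fix $\ell\neq p$. Every component of the closure in $\cS_\F$ of the reduced orbit of $y_i$ has a smooth point that is the reduction of a Weyl CM point. By Lemma \ref{lem:monodromy}, its monodromy is open in $N_i(\Q_\ell)$. So the preimage of this closure in the tower of $\ell$-power level has finitely many irreducible components. The group $N_i(\Q_\ell)$ permutes them and has no proper subgroup of finite index. Hence it preserves each of them.

Let $\widetilde Z$ be an irreducible component of the preimage of $Z$ in the tower of $\ell$-power level over $\cA_\F$. Lift $\bar y_i$ to a point $z_i\in\widetilde Z$. This identifies $N_i(\Q_\ell)$ with a subgroup of $\Sp_{2g}(\Q_\ell)$. By the previous paragraph, $z_iN_i(\Q_\ell)$ lies in an irreducible subset of the preimage of $Z$. Since $Z$ is smooth at $\bar y_i$, only one component of that preimage passes through $z_i$. Thus
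\[
z_iN_i(\Q_\ell)\subseteq\widetilde Z .
\]

Choose a nilpotent matrix $\mathsf n_i$ of norm $1$ in the Lie algebra of $N_i(\Q_\ell)$. Along a subsequence, $\mathsf n_i$ converges to a nilpotent matrix $\mathsf n\neq0$. Fix $r\in\Q_\ell$ and a finite level. For large $i$, the points $z_i\exp(r\mathsf n)$ and $z_i\exp(r\mathsf n_i)$ have the same image at this level. Every tail of the sequence $(z_i)$ is Zariski dense in $\widetilde Z$. Letting the level vary, we obtain $\widetilde Z\exp(r\mathsf n)\subseteq\widetilde Z$.

The stabiliser of $\widetilde Z$ in $\Sp_{2g}(\Q_\ell)$ is therefore unbounded. It is also open, because it contains the monodromy group. By a theorem of Tits \cite{Prasad}, it is all of $\Sp_{2g}(\Q_\ell)$. Since $\ell\neq p$ was arbitrary, $Z_0$ is stable under $\Sp_{2g}(\Afp)$. This contradicts \eqref{eq:hecke}.
\end{proof}

\end{document}
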